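\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\f}{\varphi}
\newcommand{\V}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\one}{\mathbf 1}
\renewcommand{\div}{\operatorname{div}}

\title{The 2D Euler equations in random porous media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove almost sure homogenization of the 2D incompressible Euler equations in random porous media, when the size of the obstacles is comparable to their spacing. The result holds for every statistically isotropic ergodic medium, and for ergodic media with independent vacancies. The obstacles are uniformly separated connected compact sets. They need not be smooth, and their volume fraction need not be small. Convergence of the streamfunctions follows from an analogue of domain continuity. The main step is to show that the potential flow through the medium is ergodic. For a general stationary ergodic medium, this can fail for at most countably many directions of the mean flow.
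\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with an ideal fluid moving among many small fixed obstacles. Its velocity $u_\eps$ and pressure $\pi_\eps$ satisfy
\begin{equation}\label{Euler}
\left\{
\begin{aligned}
\pa_t u_\eps+u_\eps\cdot\na u_\eps+\na\pi_\eps&=0,\quad \div u_\eps=0, && t>0,\ x\in\Omega_\eps,\\
u_\eps\cdot\nu&=0, && t>0,\ x\in\pa\Omega_\eps,
\end{aligned}
\right.
\end{equation}
where $\Omega_\eps\subset\R^2$ has holes of size $\eps$, at distance of order $\eps$ from one another. The question is to find the equation that governs the vorticity $\om_\eps=\operatorname{curl}u_\eps$ as $\eps\to0$.

\medskip
When the number of holes is fixed, such singular limits are well understood. G\'erard-Varet and Lacave \cite{GVL} showed that the Euler equations are continuous with respect to Hausdorff convergence of connected obstacles of positive capacity. Their idea is to express impermeability through a space of streamfunctions, to prove that these spaces converge ($\gamma$-convergence), and to turn weak convergence into strong convergence by an energy identity. No regularity of the boundary is involved. The $\gamma$-convergence comes from a theorem of \v Sver\'ak \cite{Sv}, which needs a bound on the number of holes. Porous media are thus outside the scope of \cite{GVL}.

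\medskip
The homogenization of \eqref{Euler} was first studied by Mikeli\'c and Paoli \cite{MP} and by Lions and Masmoudi \cite{LiM}, for periodic media in a weakly nonlinear scaling. The regimes where the holes are invisible, or act as a solid wall, are treated in \cite{BLM,LaM}. Hillairet, Lacave and Wu \cite{HLW} described the critical regime for small volume fractions. The closest work is that of Duerinckx and Gloria \cite{DG}, who derived a homogenized Euler system for periodic arrays with a fixed volume fraction.

The obstruction, stressed in \cite{DG}, lies in the transport equation. Both $u_\eps$ and $\om_\eps$ may oscillate at scale $\eps$. Vorticity could be trapped between the obstacles, or be carried at different mean speeds on different microscopic streamlines. One must therefore understand the ergodic properties of the potential flow through the infinite medium. In \cite{DG}, this is done with an extension of the Rad\'o--Kneser--Choquet theorem and criteria for unique ergodicity of flows on the torus. Such criteria are not available on a general probability space. To our knowledge, the problem has remained open for disordered media, even for equal disks placed by a hard-core Poisson process.

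\emph{Our aim is to solve it for the two basic types of disorder, statistical isotropy and independent vacancies, and for obstacles as rough as those of \cite{GVL}.}

\medskip
The medium is a random closed set $K=\bigcup_j\cC_j\subset\R^2$, with the following properties.
\begin{description}
\item[(H1) (geometry)] Each obstacle $\cC_j$ is a connected compact set with connected complement, and $0<\operatorname{diam}\cC_j\le1$. There is a deterministic $d\in(0,1]$ such that $\operatorname{dist}(\cC_i,\cC_j)\ge d$ for $i\ne j$.
\item[(H2) (ergodicity)] The law $\P$ of $K$ is invariant and ergodic under translations.
\end{description}
The fluid region $F:=\R^2\setminus K$ is open and connected, and the porosity $\theta:=\P(0\in F)$ is positive. We fix a smooth, bounded, simply connected container $D$. The domain $\Omega_\eps$ is obtained by removing from $D$ all the sets $\eps\cC_j$ that it contains.

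We consider flows with zero circulation around each obstacle, a condition propagated by Kelvin's theorem. Let $V_\eps$ be the space of functions of $H^1_0(D)$ that are constant, quasi everywhere, on each removed obstacle. A \emph{weak solution} with datum $\om^0_\eps$ is a function $\om_\eps\in L^\infty(\R^+\times\Omega_\eps)$, extended by zero to $D$, with the following property. If $u_\eps:=\na^\perp\psi_\eps=(-\pa_2\psi_\eps,\pa_1\psi_\eps)$, where
\begin{equation}\label{stream}
\psi_\eps(t)\in V_\eps,\qquad \int_D\na\psi_\eps(t)\cdot\na\f=-\int_D\om_\eps(t)\f\quad\text{for all }\f\in V_\eps,
\end{equation}
then
\begin{equation}\label{weak}
\int_0^\infty\!\!\int_D\om_\eps(\pa_t\f+u_\eps\cdot\na\f)=-\int_D\om^0_\eps\,\f(0,\cdot)
\end{equation}
for all $\f\in C_c^\infty([0,\infty)\times D)$ such that $\na\f$ vanishes near the obstacles. This is the momentum equation tested against $\na^\perp\f$. We always take the representative of $\om_\eps$ that is weakly* continuous in time. By \cite{GVL} (see Appendix \ref{appcap}), every bounded datum generates a weak solution with
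\begin{equation}\label{Lq}
\|\om_\eps(t)\|_{L^q}\le\|\om_\eps^0\|_{L^q},\qquad 1\le q\le\infty .
\end{equation}
We shall not need this solution to be unique.

\medskip
In paragraph \ref{subharm} we attach to the medium two stationary vector fields $p_1,p_2$, and a deterministic symmetric matrix $A\ge \mathrm{Id}$. It is the effective conductivity of the plane when the obstacles are perfect conductors. The homogenized system is
\begin{equation}\label{hom}
\theta\,\pa_t\om+\na^\perp\psi\cdot\na\om=0,\qquad \om|_{t=0}=\om^0,
\end{equation}
\begin{equation}\label{homell}
\div(A\na\psi)=\theta\om\ \text{ in }D,\qquad\psi|_{\pa D}=0 .
\end{equation}
A linear change of space and time variables turns it into the Euler system in a smooth simply connected domain. Hence it has a unique bounded solution for each bounded $\om^0$, and $\|\om(t)\|_{L^2}$ is conserved \cite{Yu}. Convergence will mean that, for every $t\ge0$,
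\begin{equation}\label{conv}
\om_\eps(t)\rightharpoonup\theta\om(t)\ \text{ weakly* in }L^\infty(D),\qquad
\Big\|u_\eps(t)-\sum_{i=1}^2\pa_i\psi(t)\,p_i^\perp(\cdot/\eps)\Big\|_{L^2(D)}\to0 .
\end{equation}

We shall assume one of the following two conditions.
\begin{description}
\item[(H3) (isotropy)] The law of $K$ is invariant under rotations.
\item[(H3') (vacancies)] There is a stationary ergodic family $(\cC_j,q_j)$ of obstacles satisfying (H1), with marks $q_j\in[0,1]$, from which $K$ is obtained by erasing each $\cC_j$ independently with probability $q_j$. With positive probability, some $\cC_j$ has non-empty interior and $0<q_j<1$.
\end{description}

\begin{theorem}\label{th1}
Assume (H1)--(H2), and either (H3) or (H3'). For almost every $K$, the following holds. Let $(\om_\eps)$ be any family of weak solutions, bounded in $L^\infty(\R^+\times D)$, such that $\om^0_\eps\rightharpoonup\theta\om^0$ weakly*. Then \eqref{conv} holds as $\eps\to0$, where $(\om,\psi)$ is the bounded solution of \eqref{hom}--\eqref{homell}.

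If moreover $\om^0_\eps=\om^0\one_{\Omega_\eps}$ and \eqref{Lq} holds, then $\|\om_\eps(t)-\om(t)\|_{L^2(\Omega_\eps)}\to0$ for every $t\ge0$.
\end{theorem}

Condition (H3) covers the hard-core Poisson (Mat\'ern) models with disks or with uniformly oriented grains of any shape. No mixing assumption is made. In this case $A=a\,\mathrm{Id}$, and the limit vorticity follows the usual Euler dynamics in $D$, slowed down by the factor $a$. Condition (H3') covers anisotropic examples, such as a uniformly shifted periodic array of grains, each of which is missing with an arbitrarily small probability $q>0$.

\medskip
Without these conditions, the limit equation holds up to a defect which is confined to countably many directions of the flow.

\begin{theorem}\label{th2}
Assume (H1)--(H2). There is a deterministic set $\mathcal R$, contained in a countable union of lines through the origin, such that the following holds for almost every $K$. Consider a sequence $\eps\to0$ and weak solutions with $|\om_\eps|\le M$ and $\om_\eps^0\rightharpoonup\theta\om^0$ weakly*. Then a subsequence satisfies \eqref{conv}, where $(\om,\psi)$ solves \eqref{homell} and
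\begin{equation}\label{defect}
\theta\,\pa_t\om+\div\big((\om+k)\na^\perp\psi\big)=0,\qquad\om|_{t=0}=\om^0 .
\end{equation}
Here $|k|\le2M$, and $k=0$ almost everywhere outside $\{(t,x):\na\psi(t,x)\in\mathcal R\}$.
\end{theorem}

The set $\mathcal R$ consists of the mean gradients for which the potential flow is not ergodic. Theorem \ref{th1} amounts to $\mathcal R=\emptyset$.

The proof starts with the scheme of \cite{GVL}. The two conditions that characterize $\gamma$-convergence are replaced by oscillating versions, of a kind that is classical in homogenization \cite{JKO}, and the energy identity then gives the second part of \eqref{conv}. As in \cite{DG}, the microscopic profile $f$ of the vorticity is a first integral of the potential flow. The new observation is that \emph{$f$ times the gradient of the streamfunction is again the gradient of an admissible streamfunction}. Used as a test field, it rules out trapping. Combined with the div-curl identity, it shows that first integrals in different directions are independent with respect to a certain signed measure. This proves Theorem \ref{th2} and the isotropic case (Section \ref{sec2}).

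Vacancies are treated in Section \ref{sec3}. Erasing a distant obstacle shifts the streamlines slightly, and in dimension two the sum of these shifts is too large for a first integral to survive. The limits of the results are discussed in Section \ref{sec4}. Standard facts on capacity and on stationary fields are collected in Appendices \ref{appcap} and \ref{appstat}.

\medskip
\emph{Notation.} We set $\tau_yK=K-y$. A random variable $g$ is identified with the stationary field $g(y):=g(\tau_yK)$, and $g^\eps(x):=g(x/\eps)$. We write $a\wedge b=a^\perp\cdot b$, $Q=[0,1)^2$, and $\|\cdot\|_2$ for the norm of $L^2(\R^2)$.

\section{Theorem \ref{th2}, and Theorem \ref{th1} for isotropic media}\label{sec2}

The proof has three steps. We pass to the limit in the elliptic problem \eqref{stream} (paragraph \ref{subharm}). We study the first integrals of the potential flow (paragraph \ref{subfirst}). Then we identify the flux of vorticity (paragraph \ref{subvort}). In this section, all random variables are functions of $K$.

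\subsection{Study of the streamfunctions}\label{subharm}

Let $\V=\V(K)$ be the space of functions of $H^1_\loc(\R^2)$ that are constant quasi everywhere on each $\cC_j$, and let $\V_c$ consist of those with compact support. We say that $v\in\V$ is \emph{$K$-harmonic} if $\int\na v\cdot\na\f=0$ for all $\f\in\V_c$. Such a function is harmonic in $F$ and continuous in $\R^2$, and $\na v=0$ almost everywhere on $K$ (Appendix \ref{appcap}).

Let $y_j$ be the first point of $\cC_j$ in the lexicographic order, and $B_j:=B(y_j,2)$. Let $\chi_j$ be the indicator of the $d/4$-neighborhood of $\cC_j$, mollified at scale $d/8$. Thus $\chi_j=1$ near $\cC_j$, and the $\chi_j$ have disjoint supports, contained in the $B_j$. We flatten a smooth function $\f$ near the obstacles $\eps\cC_j$ by setting
\[
\f^\flat(x):=\f(x)+\sum_j\chi_j(x/\eps)\big(\f(\eps y_j)-\f(x)\big).
\]
Let $G_i$ be the gradient of the flattened $i$-th coordinate function, for $\eps=1$. It is a bounded stationary field. Its mean is the basis vector $e_i$, because $G_i-e_i$ is the gradient of a bounded stationary function. By Taylor's formula, locally uniformly,
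\begin{equation}\label{flat}
\f^\flat=\f+O(\eps),\qquad\na\f^\flat=\sum_i\pa_i\f\,G_i^\eps+O(\eps).
\end{equation}

Let $\mathcal P$ be the space of stationary fields $G\in L^2(\P)^2$ that are almost surely the gradient of a function of $\V$. It is closed, and contains $G_1,G_2$. For $e\in\R^2$, let $p_e$ be the element of $\mathcal P$ of least norm among those with mean $e$. It is orthogonal to all elements of $\mathcal P$ with zero mean, and is linear in $e$. We set $p_i:=p_{e_i}$ and $A_{il}:=\E[p_i\cdot p_l]$. Jensen's inequality gives $A\ge\mathrm{Id}$, and orthogonality gives
\begin{equation}\label{orth}
\E[G\cdot p_e]=\E[G]\cdot Ae\qquad\text{for all }G\in\mathcal P .
\end{equation}
Almost surely, $p_e=\na\Psi_e$ for a $K$-harmonic function $\Psi_e$ (Appendix \ref{appstat}), which we normalize by $\Psi_e(0)=0$. The field $p_e^\perp$ is the potential flow with mean velocity $e^\perp$. If $e\neq0$, then $\Psi_e$ is not constant, by the ergodic theorem. As $F$ is connected, the zeros of $p_e$ in $F$ are isolated.

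The next statement takes the place of $\gamma$-convergence.

\begin{proposition}\label{mosco}
Almost surely, the following holds for every bounded open set $U$ and every $\zeta\in C_c^\infty(U)$, as $\eps\to0$.
\begin{itemize}
\item[i)] If $v_\eps\rightharpoonup v$ in $H^1(U)$, and $v_\eps$ is constant quasi everywhere on each $\eps\cC_j\subset U$, then
$\int\zeta\,\na v_\eps\cdot p_e^\eps\to\int\zeta\,\na v\cdot Ae$.
\item[ii)] There are functions $\zeta_\eps$, supported within $2\eps$ of the support of $\zeta$, such that $\zeta_\eps(\eps\,\cdot)\in\V_c$, $\|\zeta_\eps-\zeta\|_2\to0$ and $\|\na\zeta_\eps-\sum_i\pa_i\zeta\,p_i^\eps\|_2\to0$.
\end{itemize}
\end{proposition}

\begin{proof}
i) Let $w\in C_c^\infty(\R^2)$. We test the equation of $\Psi_e$, rescaled, against $\zeta^\flat(v_\eps-w^\flat)$:
\[
\int\zeta^\flat\,p_e^\eps\cdot\na v_\eps=\int\zeta^\flat\,p_e^\eps\cdot\na w^\flat-\int(v_\eps-w^\flat)\,p_e^\eps\cdot\na\zeta^\flat .
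\]
By \eqref{flat}, \eqref{orth} and the ergodic theorem, the first term on the right tends to $\int\zeta\,\na w\cdot Ae$. By Rellich's theorem, the second one is at most $C\|v-w\|_{L^2(U')}+o(1)$ in absolute value, where $U'\Subset U$ is a neighborhood of the support of $\zeta$. It remains to let $w\to v$ in $H^1(U')$.

ii) Let $r_i^\eps$ be the function with gradient $p_i^\eps-G_i^\eps$ and zero mean on a ball containing $U$. Its gradient tends weakly to zero, so that $r_i^\eps\to0$ in $L^2(U)$. By \eqref{flat}, the function $\zeta_\eps:=\zeta^\flat+\sum_i(\pa_i\zeta)^\flat r_i^\eps$ has the required properties.
\end{proof}

\begin{proposition}\label{elliptic}
Almost surely, the following holds. If at some time $\om_\eps\rightharpoonup\theta\om$ weakly* in $L^\infty(D)$, then the solutions of \eqref{stream} and \eqref{homell} satisfy $\|\na\psi_\eps-\sum_i\pa_i\psi\,p_i^\eps\|_{L^2(D)}\to0$.
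\end{proposition}

\begin{proof}
By Poincar\'e's inequality in $D$,
\begin{equation}\label{energy}
\|\psi_\eps\|_{H^1_0(D)}\le C\|\om_\eps\|_{L^\infty}.
\end{equation}
Let $\zeta\in C_c^\infty(D)$. We take $\f=\zeta_\eps$ in \eqref{stream} and use both parts of Proposition \ref{mosco}. It follows that every weak limit of $\psi_\eps$ solves \eqref{homell}. Hence $\psi_\eps\rightharpoonup\psi$, and the energies converge:
\[
\int_D|\na\psi_\eps|^2=-\int_D\om_\eps\psi_\eps\ \longrightarrow\ -\theta\int_D\om\psi=\int_DA\na\psi\cdot\na\psi .
\]
Expanding the square, and using i) again, we find
\[
\int_D\Big|\na\psi_\eps-\sum_i\pa_i\zeta\,p_i^\eps\Big|^2\ \longrightarrow\ \int_DA\na(\psi-\zeta)\cdot\na(\psi-\zeta).
\]
As $\na\psi\in C(\overline D)$, the ergodic theorem gives the same limit for $\int_D|\sum_i\pa_i(\psi-\zeta)p_i^\eps|^2$. We conclude by letting $\zeta\to\psi$ in $H^1_0(D)$.
\end{proof}

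\subsection{Study of the first integrals}\label{subfirst}

\begin{definition}
Let $e\ne0$. A bounded random variable $f$ is a first integral for $e$, written $f\in\mathcal I_e$, if almost surely $\div(fp_e^\perp)=0$ in $\mathcal D'(F)$. It is trivial if it is almost surely equal to a constant on the event $\{0\in F\}$. We say that $e$ is resonant if it has a non-trivial first integral, and we denote by $\mathcal R$ the set of resonant vectors.
\end{definition}

Resonance depends only on the line $\R e$. Near a point of $F$ where $p_e\ne0$, the condition means that $f$ is a function of $\Psi_e$. The isolated zeros of $p_e$ are removable, because $fp_e$ is locally bounded in $F$. Hence $\mathcal I_e$ is stable under composition with bounded Borel functions.

The definition says nothing about the obstacles. The boundary condition turns out to be automatic.

\begin{lemma}\label{admissible}
If $f\in\mathcal I_e$, then $fp_e\in\mathcal P$.
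\end{lemma}

\begin{proof}
Let $B$ be a ball, and $Z$ the finite set of values taken by $\Psi_e$ on the obstacles that meet $B$. Choose smooth functions $\beta_n:\R\to[0,1]$ that vanish near $Z$ and tend to $1$ on $\R\setminus Z$. The field $X_n:=f\beta_n(\Psi_e)\na\Psi_e$ is curl-free in $F$. Since $\Psi_e$ is continuous, $X_n$ vanishes near each obstacle that meets $B$. Thus $X_n=\na w_n$ in $B$, and $w_n$ is constant near each $\cC_j\subset B$, because $\cC_j$ is connected.

We have $\na\Psi_e=0$ almost everywhere on $\Psi_e^{-1}(Z)$. Therefore $X_n\to fp_e$ in $L^2(B)$. So $fp_e$ is the gradient in $B$ of a function that is constant quasi everywhere on each $\cC_j\subset B$. As $B$ is arbitrary, the lemma follows.
\end{proof}

We now introduce the Jacobian $J:=p_1\wedge p_2\in L^1(\P)$, and the signed measure
\[
\mu(f):=\E[fJ].
\]
It is carried by $\{0\in F\}$, and $\mu(1)=1$ by the div-curl identity \eqref{divcurl}. The sign of $J$ will play no role.

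\begin{lemma}\label{identities}
Let $f\in\mathcal I_e$. Then
\begin{equation}\label{id1}
\E[fp_e]=\mu(f)\,e,\qquad\mu(f)=\frac{\E[f|p_e|^2]}{\E[|p_e|^2]} .
\end{equation}
If $f'\in\mathcal I_{e'}$ and $e\wedge e'\neq0$, then
\begin{equation}\label{id2}
\mu(ff')=\mu(f)\,\mu(f').
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{admissible}, $fp_e$ and $f'p_{e'}$ are stationary gradients. Since $p_e\wedge p_{e'}=(e\wedge e')J$, identity \eqref{divcurl} reads
\[
\mu(ff')\,e\wedge e'=\E[fp_e]\wedge\E[f'p_{e'}].
\]
With $f'=1$ and $e'$ arbitrary, this gives $\E[fp_e]=\mu(f)e$. Inserting this formula, for $f$ and for $f'$, we obtain \eqref{id2}. Finally, \eqref{orth} with $G=fp_e$ gives $\E[f|p_e|^2]=\mu(f)\,e\cdot Ae$, and $e\cdot Ae=\E[|p_e|^2]$.
\end{proof}

By \eqref{id1}, every invariant part of the fluid with positive probability has a non-zero mean velocity. So there is no trapping. The independence property \eqref{id2} gives much more.

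\begin{proposition}\label{countable}
The set $\mathcal R$ is contained in a countable union of lines through the origin.
\end{proposition}

\begin{proof}
Choose one vector $e$ on each resonant line. Taking a superlevel set of a non-trivial first integral, we get a non-trivial $f_e\in\mathcal I_e$ with values in $\{0,1\}$. Since $p_e\ne0$ almost everywhere in $F$, \eqref{id1} shows that $0<\mu(f_e)<1$.

Suppose that there are uncountably many resonant lines. The space $L^1(|J|\,d\P)$ is separable. So among the chosen vectors there are $e$, and $e_n\ne e$, such that $f_{e_n}\to f_e$ in that space. By \eqref{id2},
\[
\mu(f_e)=\mu(f_e^2)=\lim_n\mu(f_ef_{e_n})=\lim_n\mu(f_e)\mu(f_{e_n})=\mu(f_e)^2,
\]
which is impossible.
\end{proof}

This proposition is an analogue of the theorem of Pugh and Shub \cite{PS} on the ergodic elements of an ergodic action of $\R^n$.

\subsection{Study of the vorticity}\label{subvort}

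We prove Theorem \ref{th2}. We first fix a countable family of test fields. For each integer $l\ge1$, let $\kappa_l$ be a smooth stationary cutoff with bounded gradient, equal to $0$ within distance $1/l$ of $K$ and to $1$ beyond distance $3/l$. Let $S$ run over a countable algebra that generates the $\sigma$-field, and $\rho$ over a countable dense subset of $C_c^\infty(\R^2)$. Set
\begin{equation}\label{testg}
g(y):=\kappa_l(y)\int\rho(y-z)\one_S(\tau_zK)\,dz .
\end{equation}
For any integrable stationary vector field $X$, stationarity gives
\[
\E[X\cdot\na g]=\E\Big[\one_S\int X(y)\cdot\na(\kappa_l\rho)(y)\,dy\Big].
\]
Hence, if $\E[X\cdot\na g]=0$ for all these $g$, then almost surely $\div X=0$ in $F$.

Let $\mathcal G$ be a countable dense $\mathbb Q$-linear subspace of $L^1(\P)$ that contains $1$, the products $p_i\wedge G_l$, and the products $p_i\wedge\na g$ for $g$ as in \eqref{testg}. We fix a realization $K$ for which Proposition \ref{elliptic} and Proposition \ref{twoscale} of Appendix \ref{appstat} hold. This choice does not depend on the solutions $\om_\eps$.

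\medskip
\emph{a) Compactness.} Let $\f\in C_c^\infty(D)$. By \eqref{weak}, \eqref{flat} and \eqref{energy}, the functions $t\mapsto\int\om_\eps(t)\f^\flat$ are uniformly Lipschitz for small $\eps$. They differ from $\int\om_\eps(t)\f$ by $O(\eps)$. So, along a subsequence, $\om_\eps(t)\rightharpoonup\theta\om(t)$ for all $t$, where $\om$ is weakly* continuous, $|\om|\le M$, and $\om(0)=\om^0$.

Proposition \ref{elliptic} gives \eqref{homell} and \eqref{conv}. By elliptic regularity, $\na\psi$ is bounded and continuous in $(t,x)$. By dominated convergence, the second limit in \eqref{conv} also holds in $L^2((0,T)\times D)$ for all $T$.

\medskip
\emph{b) The microscopic profile.} After a further extraction, Proposition \ref{twoscale} provides random variables $f(t,x)$, with $|f|\le M\one_{\{0\in F\}}$, such that
\begin{equation}\label{ts}
\iint\om_\eps\,\f\,h^\eps\ \longrightarrow\ \iint\f\;\E[f(t,x)h]
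\qquad\text{for all }\f\in C_c([0,\infty)\times D),\ h\in\mathcal G .
\end{equation}
In particular $\E f=\theta\om$. We use $\eps\f(t,x)g^\eps(x)$ as a test function in \eqref{weak}, with $\f$ smooth and $g$ as in \eqref{testg}. All terms are $O(\eps)$, except $\iint\om_\eps\f\,u_\eps\cdot(\na g)^\eps$. By \eqref{conv} and \eqref{ts},
\[
\E\big[f(t,x)\,p^\perp_{\na\psi(t,x)}\cdot\na g\big]=0\qquad\text{for almost every }(t,x).
\]
There are only countably many $g$. Therefore
\begin{equation}\label{fisfirst}
f(t,x)\in\mathcal I_{\na\psi(t,x)}\qquad\text{for almost every }(t,x)\text{ such that }\na\psi(t,x)\ne0 .
\end{equation}

\medskip
\emph{c) Limit equation.} We now use $\f^\flat$ in \eqref{weak}, for $\f\in C_c^\infty([0,\infty)\times D)$. By \eqref{flat}, \eqref{conv} and \eqref{ts},
\[
\iint\Big(\theta\om\,\pa_t\f+\sum_l\pa_l\f\;\E\big[fp_{\na\psi}\wedge G_l\big]\Big)=-\theta\int\om^0\f(0,\cdot).
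\]
Where $\na\psi\neq0$, we combine \eqref{fisfirst}, Lemma \ref{admissible}, \eqref{divcurl} and \eqref{id1}:
\[
\E\big[fp_{\na\psi}\wedge G_l\big]=\E[fp_{\na\psi}]\wedge e_l=\mu(f)\,\na^\perp\psi\cdot e_l .
\]
Where $\na\psi=0$, both sides vanish. This is \eqref{defect}, with $k:=(\mu(f)-\om)\one_{\{\na\psi\ne0\}}$. By \eqref{id1}, $|k|\le2M$. If $\na\psi(t,x)\notin\mathcal R\cup\{0\}$, then $f(t,x)=c\one_{\{0\in F\}}$ for a constant $c$. In that case $\mu(f)=c=\om(t,x)$, so that $k=0$. Together with Proposition \ref{countable}, this proves Theorem \ref{th2}.

\subsection{Conclusion of the proof}\label{subconc}

Suppose that $\mathcal R=\emptyset$. Then every limit given by Theorem \ref{th2} solves \eqref{hom}--\eqref{homell}. By uniqueness, the whole family converges. Under the additional assumptions of Theorem \ref{th1}, we use that $\one_{\Omega_\eps}\rightharpoonup\theta$ to get
\[
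\limsup_{\eps\to0}\int_{\Omega_\eps}|\om_\eps(t)-\om(t)|^2\le\theta\int_D|\om^0|^2-2\theta\int_D|\om(t)|^2+\theta\int_D|\om(t)|^2=0 .
\]
So Theorem \ref{th1} holds whenever $\mathcal R=\emptyset$.

Under (H3), rotations preserve $\P$ and the space $\mathcal P$. A rotation $R$ thus carries $p_e$ to $p_{Re}$, and $\mathcal I_e$ to $\mathcal I_{Re}$. The set $\mathcal R$ is then invariant under rotations, and Proposition \ref{countable} forces it to be empty. This settles the isotropic case.

\section{Theorem \ref{th1} for media with vacancies}\label{sec3}

By paragraph \ref{subconc}, it is enough to prove the following.

\begin{proposition}\label{vacancies}
Under (H1) and (H3'), no vector is resonant.
\end{proposition}

We first show that a first integral is a global function of $\Psi_e$ (paragraph \ref{subgeom}). We estimate the change of $\Psi_e$ caused by a vacancy (paragraph \ref{subremove}), and prove that the global function itself does not change (paragraph \ref{subpersist}). This gives the response of the first integral to each vacancy. A covariance estimate then shows that it is trivial (paragraph \ref{subconc2}). This last step is inspired by Mermin's argument against crystalline order in two dimensions \cite{Me}.

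We work on the space of configurations $(\cC_j,q_j,\sigma_j)$, where $\sigma_j=1$ if $\cC_j$ is kept and $\sigma_j=0$ if it is erased. Translations act ergodically on it (Appendix \ref{appstat}). We call $(\cC_j,q_j)$ the \emph{base}. A random variable is \emph{$k$-local} if it depends only on the base and on the $\sigma_j$ with $|y_j|\le k$. Unless stated otherwise, sums over $j$ run over the kept obstacles. We fix $e\ne0$ and $f\in\mathcal I_e$, and write $\Psi=\Psi_e$.

\subsection{Geometry of the streamlines}\label{subgeom}

A $K$-harmonic function $v$ satisfies the maximum principle on every disk $B$. Indeed, let $m=\max_{\pa B}v$. The function $(v-m)^+\one_B$ vanishes on the obstacles that meet $\pa B$. Any other obstacle lies inside or outside $B$, by connectedness. So this function belongs to $\V_c$, and testing against it gives $v\le m$ in $B$.

The functions $\eps\Psi(\cdot/\eps)$ vanish at the origin, and their gradients converge weakly to $e$ in $L^2_\loc$. By the maximum principle and the Courant--Lebesgue lemma, they are locally equicontinuous. Hence they converge locally uniformly, which means that almost surely
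\begin{equation}\label{sublinear}
\Psi(y)=e\cdot y+o(|y|)\qquad\text{as }|y|\to\infty .
\end{equation}

The next lemma is of Rad\'o--Kneser--Choquet type; see \cite{AN,DG} for periodic versions.

\begin{lemma}\label{rado}
Let $v$ be $K$-harmonic, with $v(y)=e'\cdot y+o(|y|)$ and $e'\ne0$. Then the sets $\{v>h\}$ and $\{v<h\}$ are connected for every $h$, and $\na v$ does not vanish in $F$. Moreover, for almost every $K$, each such $v$ differs from $\Psi_{e'}$ by a constant.
\end{lemma}

\begin{proof}
For each small $s>0$, the far part of the cone $\{e'\cdot y>s|y|\}$ lies in $\{v>h\}$, and all these far parts lie in the same component. The far parts of the opposite cones lie in $\{v<h\}$. So any other component $U$ of $\{v>h\}$ satisfies $|U\cap B(0,R)|=o(R^2)$.

The function $w=(v-h)\one_U$ belongs to $\V$. Let $\eta\in\V_c$ be a flattened cutoff, equal to $1$ on $B(0,R)$, supported in $B(0,2R)$, with $|\na\eta|\le C/R$. Testing against $\eta^2w$ gives $\|\na(\eta w)\|_2=\|w\na\eta\|_2$. By the Faber--Krahn inequality,
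\[
\int_{B(0,R)}w^2\le C\,|U\cap B(0,2R)|\,\|\na(\eta w)\|_2^2\le o(1)\int_{B(0,2R)}w^2 .
\]
Since $w$ grows at most linearly, iteration gives $w=0$, a contradiction. Thus $\{v>h\}$ is connected, and so is $\{v<h\}$.

Near a critical point $y\in F$ with value $h$, there are at least four sectors in which $v-h$ has alternating signs. Joining two positive sectors within $\{v>h\}$, we get a Jordan curve through $y$ that separates two negative sectors. This contradicts the connectedness of $\{v<h\}$.

Finally, let $z:=v-\Psi_{e'}$, which is $o(|y|)$ by \eqref{sublinear}. Given $y\in F$, some combination $\Psi_{a}+tz$, with $(a,t)\in\R^3\setminus\{0\}$, has a critical point at $y$. By the previous step, $a=0$. Hence $\na z(y)=0$, and $z$ is constant.
\end{proof}

Let $h$ differ from the countably many values of $\Psi$ on the obstacles. Then $\Gamma_h:=\{\Psi=h\}$ is a closed subset of the plane and a smooth one-dimensional submanifold. Its complement has exactly two components, both unbounded. So \emph{$\Gamma_h$ is a single curve, going to infinity at both ends}.

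The flux of $\na\Psi$ around each obstacle is zero, since $\int\na\Psi\cdot\na\chi_j=0$. There is thus a velocity potential $\Phi$ on $F$, with $\na\Phi=\na^\perp\Psi$. It is strictly monotone along $\Gamma_h$. We can use $(\Phi,h)$ as coordinates on a set of full measure in $F$, and
\begin{equation}\label{coord}
|\na\Psi|^2\,dy=d\Phi\,dh .
\end{equation}
If $w\in C^1(F)$ and $\na w\in L^2(F)$, then $\iint|\pa_\Phi w|^2\,d\Phi\,dh\le\int_F|\na w|^2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{sqrt}
w=O(1+|\Phi|^{1/2})\quad\text{on }\Gamma_h,\quad\text{for almost every }h .
\end{equation}
The choice $w=\log\log(3+|y|^2)$ shows that $\Phi(\Gamma_h)=\R$ for almost every $h$.

The first integral $f$ is locally a function of $\Psi$ in $F$, and the $\Gamma_h$ are connected. Hence $f(y)=H_0(\Psi(y))$ almost everywhere in $F$, for a random function $H_0\in L^\infty(\R)$. Translating the medium by $\tau_y$ replaces $H_0$ by $H_0(\cdot+\Psi(y))$. We fix a mollifier $\rho\in C_c^\infty(\R)$ and set $H:=\rho*H_0$. Then
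\begin{equation}\label{Y}
Y(y):=H(\Psi(y)),\qquad Y'(y):=H'(\Psi(y))
\end{equation}
are stationary fields, and $H,H',H''$ have deterministic bounds.

\emph{It suffices to prove that $Y'=0$ almost surely.} Indeed, $H$ is then constant. Letting $\rho$ run over an approximate identity, we find that $H_0$ is constant. This constant is invariant under translations, hence deterministic, and $f$ is trivial.

\subsection{Removal of an obstacle}\label{subremove}

Let $\cC_j$ be a kept obstacle. A superscript $(j)$ will refer to the configuration in which $\sigma_j$ is changed to $0$. Let $\dot\V\subset\dot\V^{(j)}$ be the spaces of functions in $\V(K)$ and $\V(K^{(j)})$ with square integrable gradient. Modulo constants, they are Hilbert spaces. For $\f\in\dot\V^{(j)}$, with mean $\f_{B_j}$ on $B_j$, we set
\[
\ell_j(\f):=\int\na\Psi\cdot\na\big(\chi_j(\f-\f_{B_j})\big),\qquad\lambda_j:=\|\na\Psi\|_{L^2(B_j)}>0 .
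\]
Then $|\ell_j(\f)|\le C\lambda_j\|\na\f\|_2$, and $\ell_j$ vanishes on $\dot\V$. If $\f$ has compact support, then $\f-\chi_j(\f-\f_{B_j})\in\V_c$, so that $\ell_j(\f)=\int\na\Psi\cdot\na\f$.

Let $\delta_j\in\dot\V^{(j)}$ solve $\int\na\delta_j\cdot\na\f=-\ell_j(\f)$ for all $\f\in\dot\V^{(j)}$. Then $\Psi+\delta_j$ is $K^{(j)}$-harmonic, and in particular $\delta_j$ is continuous. Moreover $\delta_j$ is orthogonal to $\dot\V$, and
\begin{equation}\label{deltaenergy}
\|\na\delta_j\|_2^2=-\ell_j(\delta_j),\qquad\|\na\delta_j\|_2\le C\lambda_j .
\end{equation}
If $\cC_j$ has non-empty interior, then $\na\delta_j\ne0$. Otherwise $\Psi$ would be harmonic in the connected set $F\cup\cC_j$ and constant on an open subset of it. We shall also use the localized function
\[
\tilde\delta_j:=\chi_j\big(\delta_j-(\delta_j)_{B_j}\big),\qquad\text{for which}\quad\|\tilde\delta_j\|_{H^1}\le C\lambda_j,\quad\delta_j-\tilde\delta_j\in\dot\V .
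\]

\begin{lemma}\label{dipoles}
Each $\delta_j$ has a finite limit at infinity, which we normalize to be $0$. For any finite sum $v=\sum a_j\delta_j$,
\begin{equation}\label{bessel}
\|\na v\|_2^2\le C\sum a_j^2\lambda_j^2 .
\end{equation}
If the obstacles in this sum lie in a ball $B$ of radius $r$, then
\begin{equation}\label{poinc}
\|v\|_{L^2(B)}\le Cr\|\na v\|_2 .
\end{equation}
Finally,
\begin{equation}\label{quadratic}
\E\sum_{|y_j|<R}\min\big(|\delta_j(0)|^2,|\delta_j(0)|\big)=o(R)\qquad\text{as }R\to\infty .
\end{equation}
\end{lemma}

\begin{proof}
The function $v$ is orthogonal to $\dot\V$, and $v-\sum a_j\tilde\delta_j\in\dot\V$. Hence $\|\na v\|_2\le\|\sum a_j\na\tilde\delta_j\|_2$. The $\tilde\delta_j$ have disjoint supports, and \eqref{bessel} follows.

Let $U$ be a disk or the exterior of a disk, whose closure does not meet the obstacles in the sum. Then $(v-\max_{\pa U}v)^+\one_U\in\dot\V$, so the maximum principle holds for $v$ in $U$, and likewise for $-v$. As $\na v\in L^2$, the oscillation of $v$ tends to zero along a sequence of large circles. Thus $v$ has a finite limit at infinity. After normalization, $v$ vanishes somewhere on each circle that surrounds the obstacles in the sum. Among the circles concentric to $B$ with radius in $(r,2r)$, there is one on which the oscillation of $v$ is at most $C\|\na v\|_2$. On that circle $|v|\le C\|\na v\|_2$, and Poincar\'e's inequality gives \eqref{poinc}.

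Now let $r\ge4$, and assume that the sum runs over $r\le|y_j|<2r$. By Fubini's theorem, we can choose two circles centered at $0$, with radii in $(r/4,r/2)$ and $(3r,4r)$, and a radial segment joining them, along which the total variation of $v$ is at most $C\|\na v\|_2$. The function $v$ has a zero on the outer circle, and obeys the maximum principle inside the inner one. So $|v(0)|\le C\|\na v\|_2$. By \eqref{bessel} and duality,
\[
\sum_{r\le|y_j|<2r}\frac{|\delta_j(0)|^2}{\lambda_j^2}\le C .
\]
Given $\Lambda>0$, we bound the minimum in \eqref{quadratic} by its first argument when $\lambda_j\le\Lambda$, and by the second one otherwise. By the Cauchy--Schwarz inequality and stationarity,
\[
\E\sum_{r\le|y_j|<2r}\min\big(|\delta_j(0)|^2,|\delta_j(0)|\big)\le C\Lambda^2+Cr\,s(\Lambda),
\qquad s(\Lambda)^2:=\E\sum_{y_j\in Q}\lambda_j^2\one_{\{\lambda_j>\Lambda\}} .
\]
Since $p_e\in L^2(\P)$, we have $s(\Lambda)\to0$ as $\Lambda\to\infty$. For the nearest obstacles, stationarity, \eqref{poinc} and \eqref{deltaenergy} give
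\[
\E\sum_{|y_j|<4}|\delta_j(0)|=\E\sum_{y_j\in Q}\int_{B(y_j,4)}|\delta_j|\le C\,\E\sum_{y_j\in Q}\lambda_j<\infty .
\]
Summing over dyadic $r$, we bound the left side of \eqref{quadratic} by $C+C\Lambda^2\log R+CR\,s(\Lambda)$. As $\Lambda$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Persistence of the first integral}\label{subpersist}

On the event $\{\sigma_j=1,\ q_j>0\}$, the law of the configuration with $\cC_j$ erased is absolutely continuous with respect to the original law. All almost sure statements therefore apply to it. In particular, by Lemma \ref{rado} and the boundedness of $\delta_j$,
\[
\Psi^{(j)}=\Psi+\delta_j-\delta_j(0).
\]
Hence $Y^{(j)}=\widehat H(\Psi+\delta_j)$, where $\widehat H$ is a translate of $H^{(j)}$. We now show that $\widehat H=H$. The reason is that both functions can be read far downstream, where the two media are hard to tell apart.

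\begin{lemma}\label{persist}
Almost surely, $Y^{(j)}=H(\Psi+\delta_j)$ for every kept obstacle with $q_j>0$.
\end{lemma}

\begin{proof}
The statement is invariant under translations, and $F$ contains a rational point. So we may work on the event $\{0\in F\}$, and normalize $\Phi(0)=\Phi^{(j)}(0)=0$.

Let $Y_k$ be the conditional expectation of $Y$ given the base and the $\sigma_i$ with $|y_i|\le k$. These variables are $k$-local and uniformly bounded, and $Y_k\to Y$ almost surely. For positive integers $n,L$, set
\[
U_{n,L}:=\{y\in F:|\Phi|<n,\ |\Psi|<L\},\qquad
T_{k,n,L}:=\frac1n\int_{U_{n,L}}|Y-Y_k|\,|\na\Psi|^2\,dy .
\]
The condition $y\in U_{n,L}$ is symmetric in the two points $0$ and $y$. Exchanging their roles by stationarity, and using \eqref{coord}, we find
\[
\E\big[|p_e|^2\,T_{k,n,L}\big]=\frac1n\,\E\Big[|Y-Y_k|\,|p_e|^2\int_{U_{n,L}}|\na\Psi|^2\Big]\le4L\,\E\big[|Y-Y_k|\,|p_e|^2\big].
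\]
The right side does not depend on $n$, and tends to $0$ as $k\to\infty$. We take $n=k^3$. As $p_e\neq0$ on $\{0\in F\}$, both $T_{k,n,L}$ and $T_{k,2n,L}$ tend to zero in probability on this event. By absolute continuity, so does $T^{(j)}_{k,2n,L}$. Along a subsequence of $k$, these limits hold almost surely, for all $L$ and $j$.

Fix $L$, take an integer $L'\ge L+2\sup|\delta_j|$, and let $E_n:=U_{n,L}\cap\{|\Phi^{(j)}|<2n\}$. Then $E_n\subset U^{(j)}_{2n,L'}$. We have $Y_k=Y_k^{(j)}$ outside $\overline{B}(y_j,k)$, and $|\na\Psi|^2\le2|\na\Psi^{(j)}|^2+2|\na\delta_j|^2$. Therefore
\[
\frac1n\int_{E_n}|Y-Y^{(j)}|\,|\na\Psi|^2\le T_{k,n,L}+4T^{(j)}_{k,2n,L'}+\frac Cn\|\na\delta_j\|_2^2+\frac Cn\int_{B(y_j,k)}|\na\Psi|^2 .
\]
The last integral is $O(k^2)$ by the ergodic theorem. So the right side tends to zero.

We now write the left side in the coordinates \eqref{coord}. For almost every $h\in(-L,L)$, estimate \eqref{sqrt} with $w=\Phi^{(j)}-\Phi$ shows that, for large $n$, the set $E_n\cap\Gamma_h$ is the whole arc $\{|\Phi|<n\}$. Along $\Gamma_h$,
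\[
|Y-Y^{(j)}|=|H(h)-\widehat H(h+\delta_j)|\ \longrightarrow\ |H(h)-\widehat H(h)|\qquad\text{as }|\Phi|\to\infty .
\]
By Fatou's lemma, $\int_{-L}^L|H-\widehat H|\,dh=0$. As $L$ is arbitrary, $\widehat H=H$.
\end{proof}

\subsection{Conclusion of the proof}\label{subconc2}

The field $W:=\sum_jq_j\na\tilde\delta_j$ is stationary and square integrable. Let $b\in\R^2$ have components $b_i:=\E[W\cdot p_i]$. By stationarity, \eqref{deltaenergy} and (H3'),
\[
b\cdot e=\E\sum_{y_j\in Q}q_j\ell_j(\delta_j)=-\E\sum_{y_j\in Q}q_j\|\na\delta_j\|_2^2<0 .
\]
In particular $b\ne0$. We fix a non-zero $\zeta\in C_c^\infty(B(0,1))$, and set
\[
\xi:=b\cdot\na\zeta\not\equiv0,\qquad\eta:=-\div(A\na\zeta).
\]
Let $g$ be a bounded $k$-local random variable. We shall prove that $\E[gY']=0$ by computing in two ways the correlation of
\[
Z_\eps:=\int\eta\,(gY)^\eps\,dx\qquad\text{and}\qquad S_\eps:=\eps\sum_{\text{all }j}\xi(\eps y_j)\,(\sigma_j-1+q_j).
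\]
The last sum runs over all obstacles of the base.

\medskip
\emph{a) The correlation tends to zero.} The variable $Z_\eps$ is bounded, and tends almost surely to $\E[gY]\int\eta=0$. Given the base, $S_\eps$ is a sum of $O(\eps^{-2})$ independent centered terms of size $O(\eps)$. Hence $\E S_\eps^2\le C$, and
\begin{equation}\label{cov0}
\E[Z_\eps S_\eps]\to0 .
\end{equation}

\medskip
\emph{b) Linearization.} We condition the $j$-th term on everything except $\sigma_j$. This gives
\[
-\E[Z_\eps S_\eps]=\eps\,\E\sum_j\xi(\eps y_j)\,q_j\,\big(Z_\eps^{(j)}-Z_\eps\big),
\]
with a sum over the kept obstacles. The fields $g$ and $g^{(j)}$ agree outside $\overline B(y_j,k)$. Replacing $g^{(j)}$ by $g$ thus changes $Z_\eps^{(j)}$ by $O(\eps^2)$, and the right side by $O(\eps)$. By Lemma \ref{persist} and Taylor's formula,
\[
Y^{(j)}-Y=Y'\delta_j+O\big(\min(|\delta_j|^2,|\delta_j|)\big).
\]
By stationarity and \eqref{quadratic} with $R=2/\eps$, the total contribution of these remainders is $o(1)$. We obtain
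\begin{equation}\label{cov1}
-\E[Z_\eps S_\eps]=\E X_\eps+o(1),\qquad X_\eps:=\int\eta\,(gY')^\eps\,v_\eps\,dx,
\end{equation}
where
\[
v_\eps(x):=\eps\sum_j\xi(\eps y_j)\,q_j\,\delta_j(x/\eps).
\]

\medskip
\emph{c) Limit of the linear term.} By \eqref{bessel} and \eqref{poinc}, for small $\eps$,
\[
\|v_\eps\|^2_{H^1(B(0,2))}\le C\eps^2\sum_{|y_j|<1/\eps}\lambda_j^2\le C\int_{B(0,2)}|p_e^\eps|^2 .
\]
So $X_\eps$ is bounded in mean square, and almost surely $v_\eps$ stays bounded in $H^1(B(0,2))$ as $\eps\to0$. Fix a typical configuration, and a sequence along which $v_\eps\rightharpoonup v$. By Rellich's theorem and the ergodic theorem,
\[
X_\eps\to\E[gY']\int\eta v=\E[gY']\int A\na v\cdot\na\zeta .
\]

To compute the last integral, define $\tilde v_\eps$ like $v_\eps$, with $\tilde\delta_j$ in place of $\delta_j$. Then $\|\tilde v_\eps\|_2\to0$ and $\|\na\tilde v_\eps-\xi W^\eps\|_2\to0$. The difference $v_\eps-\tilde v_\eps$ is constant on each obstacle of $\eps K$, and converges weakly to $v$. Let $\zeta_\eps$ be given by Proposition \ref{mosco}. Since the $\delta_j$ are orthogonal to $\dot\V$,
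\[
0=\int\na v_\eps\cdot\na\zeta_\eps=\sum_i\int\pa_i\zeta\,\na(v_\eps-\tilde v_\eps)\cdot p_i^\eps+\sum_i\int\xi\,\pa_i\zeta\,(W\cdot p_i)^\eps+o(1).
\]
By Proposition \ref{mosco} i) and the ergodic theorem, this yields $\int A\na v\cdot\na\zeta=-\int\xi^2$. The value does not depend on the sequence. Hence
\[
X_\eps\to-\E[gY']\int\xi^2
\]
almost surely, and in expectation thanks to the mean square bound.

\medskip
Comparing with \eqref{cov0} and \eqref{cov1}, we get $\E[gY']=0$. Bounded local variables are dense in $L^2$, so that $Y'=0$. This proves Proposition \ref{vacancies}, and completes the proof of Theorem \ref{th1}.

\section{Final remarks}\label{sec4}

\subsection{Resonant media}

Proposition \ref{countable} cannot be improved in general. For a uniformly shifted $\Z^2$-periodic medium and $e\in\Z^2\setminus\{0\}$, normalize $\Psi_e$ to vanish at a point of the lattice. Then $\cos(2\pi\Psi_e)$ is a non-trivial first integral, so all rational directions are resonant. Periodic media are therefore covered by Theorem \ref{th2} only, and our results do not contain those of \cite{DG}. We do not know whether the defect $k$ in \eqref{defect} can be non-zero for some resonant medium.

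Proposition \ref{vacancies} also needs some assumption on the shapes. In a periodic array of horizontal slits with random vacancies, the uniform horizontal flow is undisturbed, and the height modulo the period is a first integral.

\subsection{Passive tracers}

In paragraph \ref{subvort}, the relation between $\om_\eps$ and $u_\eps$ serves only to obtain the strong limit in \eqref{conv}. The rest of the argument applies to any uniformly bounded scalars $c_\eps$ that vanish on the obstacles and are transported by $u_\eps$ in the sense of \eqref{weak}. Under the assumptions of Theorem \ref{th1}, every weak* limit $\theta c$ of such scalars satisfies $\pa_tc+\theta^{-1}\na^\perp\psi\cdot\na c=0$. Thus the medium produces no dispersion on this time scale. The proof is qualitative and gives no rate of convergence.

\appendix

\section{Capacity and weak solutions}\label{appcap}

We refer to \cite{HP} for Sobolev capacity. Functions of $H^1_\loc$ are identified with their quasi-continuous representatives. Convergence in $H^1$ implies convergence quasi everywhere along a subsequence. A connected compact set $\cC$ with more than one point has positive capacity, and being constant quasi everywhere on $\cC$ is a closed linear condition in $H^1$. If $U\subset D$ is open, a function of $H^1_0(D)$ belongs to $H^1_0(U)$ if and only if it vanishes quasi everywhere on $D\setminus U$.

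In the plane, every boundary point of such a set $\cC$ satisfies Wiener's criterion. Consequently, an $H^1$ function that is harmonic off $\cC$ in a neighborhood of $\cC$, and constant quasi everywhere on $\cC$, is continuous in that neighborhood \cite[Chapter 6]{HKM}.

\medskip
For the reader's convenience, we recall the existence argument of \cite{GVL} in our setting. Fix $\eps$. Level curves of the exterior Riemann maps enclose the obstacles in decreasing sequences of smooth Jordan domains. This gives smooth domains $\Omega^n$ increasing to $\Omega_\eps$. The corresponding spaces of streamfunctions $V^n$ increase, and their union is dense in $V_\eps$, by the above description of $H^1_0$.

Let $\om^n$ be the Yudovich solution in $\Omega^n$ with datum $\om^0_\eps\one_{\Omega^n}$ and zero circulations. It satisfies \eqref{Lq}. By equicontinuity in time, a subsequence converges weakly*, at every time, to some $\om_\eps$. The streamfunction $\psi^n(t)$ is the orthogonal projection on $V^n$ of the solution in $H^1_0(D)$ of $\Delta\phi=\om^n(t)$. So it converges strongly in $H^1_0(D)$ to the solution of \eqref{stream}. One can then pass to the limit in \eqref{weak} and \eqref{Lq}.

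\section{Stationary fields}\label{appstat}

We use two classical facts \cite[Chapter 7]{JKO}. The first is the ergodic theorem: if $g\in L^q(\P)$ with $1\le q<\infty$, then almost surely $g^\eps\rightharpoonup\E g$ weakly in $L^q_\loc(\R^2)$. The second is the div-curl identity: if $G,G'$ are square integrable stationary fields with curl-free realizations, then
\begin{equation}\label{divcurl}
\E[G\wedge G']=\E[G]\wedge\E[G'].
\end{equation}

\medskip
\emph{The equation for $\Psi_e$.} Let $\f(K,\cdot)\in\V_c(K)$ be measurable in $K$, supported in a fixed ball, and uniformly bounded in $H^1$. The gradient $G$ of the stationary function $y\mapsto\int\f(\tau_zK,y-z)\,dz$ belongs to $\mathcal P$ and has zero mean. By \eqref{orth} and stationarity,
\[
0=\E[G\cdot p_e]=\E\int\na\f(K,y)\cdot p_e(y)\,dy .
\]
Consider the Hilbert space of functions of $\V_c(K)$ that vanish outside the ball. Taking for $\f$ the normalized Riesz representative of $\phi\mapsto\int\na\phi\cdot p_e$ in this space, we see that this functional vanishes almost surely. Hence $\Psi_e$ is $K$-harmonic.

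\medskip
\emph{Ergodicity under (H3').} Let $g$ be bounded and $k$-local, and let $\bar g$ be its conditional expectation given the base. The values of $g-\bar g$ at points more than $2k$ apart are uncorrelated, so its spatial averages tend to zero in $L^2$. Those of $\bar g$ tend to $\E g$, because the base is ergodic. By density, the same limit holds for every $g\in L^2$, which is ergodicity.

\medskip
The last statement is a form of stochastic two-scale compactness, as in \cite{ZP}.

\begin{proposition}\label{twoscale}
Let $\mathcal G$ be a countable dense $\mathbb Q$-linear subspace of $L^1(\P)$. For almost every $K$, the following holds. Consider a sequence $\eps\to0$ and functions with $|\om_\eps|\le M\one_{\Omega_\eps}$ on $\R^+\times D$. Then there are a subsequence and a jointly measurable $f$, with $|f|\le M\one_{\{0\in F\}}$, for which \eqref{ts} holds.
\end{proposition}

\begin{proof}
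Take $K$ such that the ergodic theorem holds for $|h|\one_{\{0\in F\}}$, for all $h\in\mathcal G$. Consider the finite sums $\sum_l\one_{R_l}(t,x)h_l$, where $h_l\in\mathcal G$ and the $R_l$ are disjoint rational boxes, relatively compact in $[0,\infty)\times D$. They form a countable dense $\mathbb Q$-linear subspace of $L^1(dt\,dx\,d\P)$. After a diagonal extraction, $\sum_l\iint_{R_l}\om_\eps h_l^\eps$ converges for each such sum. The limit is at most $M\sum_l|R_l|\,\E[|h_l|\one_{\{0\in F\}}]$ in absolute value. By duality, it is represented by a function $f$ with $|f|\le M\one_{\{0\in F\}}$. We obtain \eqref{ts} by approximating $\f$ uniformly with step functions.
\end{proof}

\end{document}
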